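\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ind}{\on{Ind}}
\newcommand{\Aut}{\on{Aut}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\tr}{\on{tr}}
\newcommand{\val}{\on{val}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\RE}{\on{Re}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bs}{\backslash}
\newcommand{\ov}{\overline}
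\newcommand{\dm}{d^\times}

\begin{document}
\title{The Braverman--Kazhdan kernel of $p$-adic $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an explicit formula for the kernel of the non-linear Fourier transform of
Braverman and Kazhdan on $\GL_n(F)$, for every representation of the dual group and every
$p$-adic field $F$ with $p>n$. The formula consists of exponential integrals over tori and
involves no representation of $\GL_n(F)$. More generally, it reconstructs an element of the
Bernstein center from its restrictions to the maximal tori. As a corollary we obtain a
Gelfand--Graev character formula in every rank. The proof combines a Mellin--Barnes recursion
for Bessel distributions with an expression for the Plancherel measure as an analytically
continued integral over characters of tori.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
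\tableofcontents

\section{Introduction}

Braverman and Kazhdan \cite{BK} attached a non-linear Fourier transform to a reductive group
over a local field and a representation of its dual group, and asked for a formula for its
kernel. They also made an analogous conjecture over finite fields, which is now a theorem
\cite{CN,Ch,LL}. We answer the original question for $\GL_n$ over a $p$-adic field with $p>n$.

\subsection{The Braverman--Kazhdan kernel}
Let $F$ be a finite extension of $\mathbb Q_p$, with ring of integers $\cO$, uniformizer
$\varpi$ and residue field of order $q$. Fix an additive character $\psi$ of conductor $\cO$.
Let $G=\GL_n(F)$, let $\mu$ be its Plancherel measure, and let $\Theta_\pi$ be the character
of $\pi$. A locally bounded measurable function $z$ on the tempered dual defines an invariant
distribution
\begin{equation}\label{def}
\Phi_z(f)=\int z(\pi)\,\Theta_\pi(f)\,d\mu(\pi),\qquad f\in C_c^\infty(G),
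\end{equation}
which acts on $\pi^\vee$ by $z(\pi)$. For an algebraic representation $\rho$ of $\GL_n(\bC)$,
the \emph{Braverman--Kazhdan kernel} $\Phi_\rho$ is obtained by taking
$z(\pi)=\gamma(\frac12,\pi,\rho,\psi)$. For the standard representation it is
$\psi(\tr g)|\det g|^{n/2}dg$.

This spectral definition suffices for the local functional equation \cite{Ge,HY}. The aim of
\cite{BK}, however, is to reach automorphic $L$-functions through a Poisson summation formula,
and for that one wants an expression in which the representations $\pi$ do not occur. Over a
finite field the kernel is an average, over maximal tori, of Deligne--Lusztig inductions of
Kloosterman sums \cite{LL}. Over a local field one may try to glue the kernels of the maximal
tori \cite{Ng}, but Lafforgue showed that this fails already in rank one (see
\cite[\S1.1]{LN}). Formulas are known for tori and for special $\rho$, such as the standard
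representation for $\mathbb G_m\times\mathrm{Sp}_{2n}$ \cite{JLZ}. For arbitrary $\rho$, the
closest earlier result is that of Luo and Ng\^o \cite{LN}, who treat $\mathrm{SL}_2$ and
$\GL_2$ with $p\neq2$. To our knowledge no formula for arbitrary $\rho$ was known in higher
rank; see the survey \cite{Lu}.

\subsection{Exponential integrals over tori}\label{integrals}
Let $E$ be an \'etale $F$-algebra. Put $|x|=|\Nm_{E/F}x|$ and $\dm x=dx/|x|$, where $dx$ is
self-dual for $\psi\circ\tr$. Let $\kappa_E$ be the quadratic character of $F^\times$ attached
to the discriminant of $E$, and let $\lambda_E$ be the Langlands constant, a fourth root of
unity. Put $E^{(0)}=\cO_E^\times$ and $E^{(R)}=1+\varpi^R\cO_E$ for $R\geq1$. Let $\delta^R_E$
be the characteristic function of $E^{(R)}$ divided by its volume, and set
\[\psi_E^R(x)=\int\psi(\tr xu)\,\delta_E^R(u)\,\dm u .\]
For $R\geq1$ this is $\psi(\tr x)$, cut off to the lattice dual to $\varpi^R\cO_E$.

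Write $E\otimes E=E\times Y_E$, where the first factor is the diagonal. The algebra $Y_E$ has
two norm maps to $E$. Their quotient is a homomorphism $\alpha:Y_E^\times\to E^\times$, which
geometrically is the product of the coroots. A field factor $L$ of $Y_E$ is \emph{inner} if it
lies in $M\otimes M$ for a single field factor $M$ of $E$, and \emph{outer} otherwise. Put
\[\Psi^R_E(s,y)=\prod_{L\text{ inner}}\big(\psi_L^R(y_L)-\psi_L^0(y_L)\big)|y_L|
\prod_{L\text{ outer}}\big(\psi_L^R(y_L)-1\big)|y_L|^{1-s},\qquad y\in Y_E^\times .\]

Consider chains $(E_1,\dots,E_n)$ of \'etale algebras with $\dim E_k=k$. There are finitely
many up to isomorphism. Let $X_k=E_k\otimes E_{k+1}$, with norms $\Nm^-$ to $E_k$ and $\Nm^+$
to $E_{k+1}$. Let $A=(F^\times)^n$. For $a\in A$, $x_k\in X_k^\times$ and
$y_k\in Y_{E_k}^\times$ put
\[b_k=(-1)^{k-1}a_k\,\alpha(y_k)\,\Nm^-(x_k)\,\Nm^+(x_{k-1})^{-1}\in E_k^\times
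\qquad(1\le k\le n),\]
omitting the factors with $x_0$ and $x_n$. Given a function $\phi_E\in C_c^\infty(E^\times)$
for each $E$ of degree $n$, define
\begin{equation}\label{K}
\begin{split}
\cK^R_\phi(a;s)=\sum_{(E_k)}\ \prod_{k=1}^n\frac{\kappa_{E_k}(a_k)}{|\Aut E_k|}
\int\phi_{E_n}(b_n)&\prod_{k=1}^{n-1}\lambda_{X_k}\,\delta^R_{E_k}(b_k)\,
\psi^R_{X_k}(x_k)\,|x_k|^{1/2}\,\dm x_k\\
\times&\prod_{k=1}^n\Psi^R_{E_k}(s,y_k)\,\dm y_k .
\end{split}
\end{equation}

The functions $\phi_E$ attached to $\rho$ are Kloosterman integrals. By the Jacobi--Trudi
identity we can write $\rho=\rho_+-\rho_-$, where $\rho_\pm$ are sums of tensor products of
symmetric powers and even powers of the determinant. Then $\rho_\pm$ has a basis of weight
vectors which is permuted by $S_n$. The algebra $E$ gives a homomorphism
$\on{Gal}(\bar F/F)\to S_n$, so these bases become Galois sets and define \'etale algebras
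$D_\pm$. Sending a basis vector to its weight defines homomorphisms of tori
$\wt_\pm:D_\pm^\times\to E^\times$. For $d\in\bZ$ and $r\geq1$ put
\begin{equation}\label{phi}
\phi^{d,r}_E(b)=\frac{\lambda_{D_+}}{\lambda_{D_-}}\int_{|x|=q^d|y|}
\delta_E^r\Big(b\,\frac{\wt_-(y)}{\wt_+(x)}\Big)\,\psi^r_{D_+}(x)
\prod_{L}\big(\psi^r_L(-y_L)-1\big)\,|x|^{1/2}|y|^{1/2}\,\dm x\,\dm y .
\end{equation}
Here $x\in D_+^\times$, $y\in D_-^\times$, and $L$ runs over the field factors of $D_-$. The
integrand has compact support. For $\rho=\on{Sym}^k$, for example, there is no variable $y$.

It remains to pass from $A$ to $G$. Let $U\subset G$ be the upper unipotent subgroup, with the
character $\psi(u)=\psi(\sum u_{i,i+1})$, and let $P$ be the group of matrices with last row
$(0,\dots,0,1)$. For $h\in\GL_{n-1}(F)$ put
\[w(h)=\begin{pmatrix}0&1\\(-1)^{n-1}h&0\end{pmatrix}.\]
Define an antidiagonal matrix $\dot a$ by $\dot a=a_1$ if $n=1$, and
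$\dot a=a_n\,w(\dot a')$ with $a'=(a_1,\dots,a_{n-1})$ if $n>1$. Set
\[O(a,f)=\int_{U\times U}f(u_1\dot au_2)\psi(u_1u_2)\,du_1du_2,\qquad
\Delta(a)=\prod_k|a_k|^{k(n-k)},\qquad f^h(g)=f(h^{-1}gh).\]

\subsection{The main result}
A character $\theta$ of $E^\times$ gives an $n$-dimensional representation $\Ind\theta$ of the
Weil group $W_F$, and hence a point of the Bernstein variety of $G$. We call a regular function
$z$ on this variety \emph{finite} if it is supported on finitely many components. Its
restrictions to the tori are the functions
\[z_E(b)=\int_{\widehat{E^\times}}z(\Ind\theta)\,\theta(b)\,d\theta\ \in C_c^\infty(E^\times),\]
where $d\theta$ is dual to $\dm x$.

\begin{thm}\label{main}
Assume $p>n$. Let $z$ be a finite regular function and let $\phi=(z_E)$.
\begin{enumerate}
\item For large $R$, the integrals in \eqref{K} converge absolutely for $\RE s>1$, and
$\cK_\phi^R(a;s)$ is a rational function of $q^{-s}$ which is regular at $s=0$.
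\item The value $\cK_\phi(a)=\cK^R_\phi(a;0)$ is independent of $R$ once $R$ is large, locally
uniformly in $a$. The function $\cK_\phi$ is locally constant and lies in
$L^2(A,\Delta\,\dm a)$.
\item For every $f\in C_c^\infty(G)$,
\[\Phi_z(f)=\int_{U\bs P}\Big(\int_A\cK_\phi(a)\,O(a,f^h)\,\Delta(a)\,\dm a\Big)dh,\]
and each of the two integrals converges absolutely.
\end{enumerate}
\end{thm}

\begin{thm}\label{kernel}
Assume $p>n$, and let $\rho$ be any algebraic representation of $\GL_n(\bC)$. Parts (1) and (2)
of Theorem \ref{main} hold for the families $\phi^{d,r}$. If $f\in C_c^\infty(G)$ is
bi-invariant under $1+\varpi^rM_n(\cO)$, then
\[\Phi_\rho(f)=\sum_{d\in\bZ}\int_{U\bs P}
\Big(\int_A\cK_{\phi^{d,r}}(a)\,O(a,f^h)\,\Delta(a)\,\dm a\Big)dh .\]
The series converges absolutely. If scalars $c$ act in $\rho$ by $c^e$ with $e\neq0$, as is
assumed in \cite{BK}, then only finitely many terms are nonzero.
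\end{thm}

\begin{remark}
A finite regular function for a product $\prod\GL_{n_i}$ is a sum of products of such
functions. Hence both theorems extend to these groups for $p>\max n_i$, with one chain for each
factor. This includes the triple product $\gamma$-factors in all ranks.
\end{remark}

\begin{remark}
Theorem \ref{main} needs a hypothesis on $p$. For $n=p=2$ the exceptional supercuspidal
components contain no point $\Ind\theta$, so $z$ is not determined by the $z_E$. For every $p$,
Theorem \ref{MB} below gives a formula in terms of $\gamma$-factors of representations of
$W_F$.
\end{remark}

\begin{remark}
Braverman and Kazhdan suggested obtaining $\Phi_\rho$ by descent along a birational action of
the Weyl group. Our formula has a different shape, and we make no claim about that recipe, nor
about local integrability of $\Phi_\rho$. The subtractions in $\Psi^R_E$ have a concrete
meaning. Subtracting $1$ and continuing to $s=0$ produces the generalized Steinberg
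representations. Subtracting $\psi^0_L$ prevents a supercuspidal representation from being
counted on several tori.
\end{remark}

\subsection{Applications}
Let $p>n$ and let $\pi$ be a unitary supercuspidal representation. Its Langlands parameter is
$\Ind\theta$ for a character $\theta$ of a field $E$ of degree $n$. Define
$j^R_{E,\theta}(a;s)$ by making the following changes in \eqref{K}: fix $E_n=E$, omit
$|\Aut E_n|$ and the variable $y_n$ with its factor $\Psi^R_{E_n}$, and replace
$\phi_{E_n}(b_n)$ by $\theta(a_n/\Nm^+x_{n-1})$.

\begin{corollary}\label{character}
The value $j_{E,\theta}(a)=j^R_{E,\theta}(a;0)$ is independent of $R$ for large $R$, and
\[\Theta_\pi(f)=\int_{U\bs P}\Big(\int_Aj_{E,\theta}(a)\,O(a,f^h)\,\Delta(a)\,\dm a\Big)dh .\]
\end{corollary}

Thus the character of $\pi$ is an explicit integral transform of $\theta$, valid on all of $G$.
For $n=2$, $j_{E,\theta}$ is the Kloosterman integral over a norm fiber that underlies the
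character formula of Gelfand and Graev \cite{GG}. A formula for this lifting in higher rank was
sought by Kazhdan \cite{Ka}, by S.~Gelfand and Kazhdan \cite{GK}, and in \cite{BK}. It is also
the stable transfer from tori considered by Langlands \cite{La}. We do not compare our formula
with the conjectural ones in \cite{Ka,GK,BK}.

\subsection{Outline of the proof}
There are three steps.

Step 1. We prove a Parseval identity for the integrals $O(a,f)$ (Theorem \ref{parseval}). For
$\mathrm{PGL}_2$, compare \cite{Fe}. It shows that $\Phi_z$ is recovered from one function
$k_z$ on $A$, with no contribution from the smaller Bruhat cells.

Step 2. The functional equation for $\GL_k\times\GL_{k-1}$ expresses $k_z$ as an iterated
Plancherel integral of $\gamma$-factors (Theorem \ref{MB}). This is a $p$-adic counterpart of
the Mellin--Barnes formula of Kharchev and Lebedev \cite{KL}. Related uses of the functional
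equation for Bessel functions appear in \cite{Cha}, and over finite fields in \cite{Ze}.

Step 3. For $p>n$ we write the whole Plancherel measure, discrete series included, as an
analytically continued integral over characters of tori (Theorem \ref{abel}). The underlying
contour identity is a variant of the string expansions of \cite{HO,BC}, and we prove it
directly. All $\gamma$-factors are now abelian, and Mellin inversion gives \eqref{K}.

\subsection{Organization}
Section 2 fixes notation and states the results we quote. Sections 3, 4 and 5 carry out the
three steps. Section 6 proves Theorems \ref{main} and \ref{kernel} and Corollary
\ref{character}. The hypothesis $p>n$ is not used in Sections 3 and 4.

\section{Notations}

\subsection{}
We write $G_n,U_n,P_n$ when the rank matters. Let $N\cong F^{n-1}$ be the unipotent radical of
$P$, and embed $G_{n-1}$ in $P$ by $h\mapsto\on{diag}(h,1)$. Put $K_m=1+\varpi^mM_n(\cO)$. We
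use the measures $dg=|\det g|^{-n}\prod dg_{ij}$ and $du=\prod du_{ij}$, and give
$U\bs P=U_{n-1}\bs G_{n-1}$ the quotient measure.

\subsection{Local factors}
For a representation $V$ of $W_F$ with Artin conductor $\fa(V)$, put
\[\gamma(s,V)=\epsilon(\tfrac12,V,\psi)\,q^{\fa(V)(1/2-s)}\,\frac{L(1-s,V^\vee)}{L(s,V)}
=\sum_{d\in\bZ}\gamma_d(V)\,q^{d(1/2-s)},\]
where the expansion is the one valid for $\RE s\ll0$. The $\gamma$-factor of a Weil--Deligne
representation is that of its underlying semisimple representation of $W_F$. For a character
$\theta$ of $E^\times$, let $\gamma(s,\theta)$ be the product of Tate's factors with respect to
$\psi\circ\tr$. Then
\[\gamma(s,\Ind\theta)=\lambda_E\,\gamma(s,\theta),\qquad
\det\Ind\theta=\kappa_E\cdot\theta|_{F^\times}.\]
By Mackey's formula, $\Ind\theta\otimes\Ind\theta'$ is induced from the character
$(\theta\circ\Nm)(\theta'\circ\Nm)$ of $(E\otimes E')^\times$.

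\begin{lemma}\label{tate}
Let $L$ be a field, $R\geq1$, and $\chi$ a unitary character of $L^\times/L^{(R)}$. The integral
$\int g(x)\chi(x)^{-1}|x|^{1-s}\dm x$ equals $\gamma(s,\chi)$ for $g=\psi^R_L$ and $\RE s<1$,
and also for $g=\psi_L^R-1$ and $\RE s>1$. For $g=\psi^R_L-\psi^0_L$ and any $s$, it equals
$\gamma(s,\chi)$ if $\chi$ is ramified and $0$ otherwise.
\end{lemma}
\begin{proof}
The first case is Tate's functional equation for $\delta^R_L$, whose Fourier transform is
$\psi^R_L$. The second follows because the Mellin transforms of $1_{\cO_L}$ and
$1_{\cO_L}-1$ are the same rational function. In the third, $g$ has compact support in
$L^\times$, and $\psi^0_L$ is the average of $\psi^R_L$ over $\cO_L^\times$.
\end{proof}

\subsection{The Bernstein variety}
By the local Langlands correspondence \cite{HT,He}, the Bernstein variety of $G_n$ is the set
$\fX_n$ of semisimple $n$-dimensional representations of $W_F$. Its regular functions form the
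Bernstein center \cite{BD}. We write $V_\pi$ for the point attached to $\pi$. The central
character of $\pi$ is $\det V_\pi$, and
$\gamma(s,\pi,\rho,\psi)=\gamma(s,\rho\circ V_\pi)$. A component of $\fX_n$ is obtained by
twisting the irreducible summands of one point by unramified characters. In the twisting
parameters, $\epsilon$-factors are monomials and inverse $L$-factors are Laurent polynomials.
Hence $\gamma_d(\rho\circ V)$ and $\gamma_d(V\otimes V'^\vee)$ are regular functions.

Let $\fX_n^{<R}$ be the finite union of components on which the ramification group $I_F^R$
(upper numbering) acts trivially. The correspondence preserves depth \cite{ABPS}, so
$\pi^{K_R}\neq0$ implies $V_\pi\in\fX_n^{<R}$. If $p>n$, then $E$ is tame, so
$\Ind\theta\in\fX_n^{<R}$ exactly when $\theta$ is trivial on $E^{(R)}$.

\subsection{The Plancherel measure}
We have $f(1)=\int\Theta_\pi(f)\,d\mu(\pi)$. The results of Harish-Chandra \cite{Wa}, Shahidi
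\cite{Sh} and Hiraga--Ichino--Ikeda \cite[Theorem 3.1]{HII} (see also \cite{BP}) give, for our
measures,
\begin{equation}\label{planch}
\int z\,d\mu=\sum_{k}\frac1{k!}\sum_{n_1+\dots+n_k=n}\int z(\pi_1\times\dots\times\pi_k)
\prod_{i\neq j}\big|\gamma(0,V_{\pi_i}\otimes V_{\pi_j}^\vee)\big|\,d\pi_1\cdots d\pi_k .
\end{equation}
Here $\pi_i$ runs over the unitary discrete series of $G_{n_i}$. On the circle of unramified
unitary twists of a discrete series $\pi$, the measure $d\pi$ is rotation invariant, of mass
\begin{equation}\label{mass}
\frac{1}{\mathsf f\,(1-q^{-1})}\,
\lim_{s\to0}\Big|\frac{\gamma(s,V_\pi\otimes V_\pi^\vee)}{\gamma(s,1)}\Big|,
\end{equation}
where $\mathsf f$ is the number of unramified characters $\chi$ with $\pi\otimes\chi\cong\pi$.

\subsection{Whittaker models}
A tempered representation $\pi$ has a Whittaker model $\cW(\pi)$ with respect to $\psi$. We use
three facts about it.
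\begin{enumerate}
\item[(W1)] Restriction to $P$ is injective on $\cW(\pi)$, and its image contains
$C_c^\infty(U\bs P,\psi)$. The integral $\langle W,W'\rangle=\int_{U\bs P}W\ov{W'}$ converges
and is a $G$-invariant inner product \cite{BZ,Be}.
\item[(W2)] For $W\in\cW(\pi)$ and $W'\in\cW(\tau)$, with $\tau$ tempered on $G_{n-1}$,
\[\int W(w(h))\ov{W'(h)}\,|\det h|^{s-\frac12}dh
=\gamma(s,V_\pi\otimes V_\tau^\vee)\int W(h)\ov{W'(h)}\,|\det h|^{s-\frac12}dh\]
as rational functions of $q^{-s}$. The integrals are over $U_{n-1}\bs G_{n-1}$, and the first
converges for $\RE s\ll0$. This is \cite[Theorem 2.7]{JPSS} after a change of variable. The
sign in $w(h)$ absorbs the factor $\det V_\tau(-1)^{n-1}$.
\item[(W3)] There is a $W\in\cW(\pi)$ with $W(1)=1$ which is fixed by $K_m$ whenever $m\geq1$
is at least the conductor of $\pi$ \cite{Ma}. The conductor is bounded on each component of
$\fX_n$.
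\end{enumerate}

\section{Bessel distributions and orbital integrals}

\subsection{Howe vectors}
For $m\geq1$ let $H_m$ be the group of $g$ with $(g-1)_{ij}\in\varpi^{m(1+2i-2j)}\cO$. It is
conjugate to $K_m$ by a diagonal matrix, and $\psi(g)=\psi(\sum g_{i,i+1})$ is a character of
$H_m$. It is the product of $U(m)=H_m\cap U$ and a lower triangular subgroup of $K_m$. The
groups $U(m)$ exhaust $U$. The next lemma is well known (see \cite{Ba,LM}); we include the
proof to fix the constants.

\begin{lemma}\label{howe}
(1) Let $\varphi$ be a function on $P$ with $\varphi(uxh)=\psi(u)\psi(h)\varphi(x)$ for
$u\in U$ and $h\in H_m\cap P$. Then $\varphi$ is supported on $U(H_m\cap P)$, and this set has
measure $\on{vol}(U(m))^{-1}$ in $U\bs P$.

(2) If $W,W'\in\cW(\pi)$ are fixed by $K_m$, then
$\int_{U(m)}\langle\pi(u)W,W'\rangle\psi(u)^{-1}du=W(1)\ov{W'(1)}$.
\end{lemma}
\begin{proof}
(1) Let $x\in G_{n-1}$ have last row $e$, and suppose $\varphi(x)\neq0$. For $v\in N$ we have
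$\varphi(xv)=\psi(ev)\varphi(x)$. So $e-(0,\dots,0,1)$ lies in the lattice dual to
$N\cap H_m$. This says exactly that $e$ is the last row of an element of $H_m\cap G_{n-1}$.
Thus $x\in P_{n-1}(H_m\cap G_{n-1})$, and the support statement follows by induction on $n$.
The measure of the support is the additive volume of the lower triangular part of
$H_m\cap G_{n-1}$. Its $(i,j)$ entry and the $(j,i+1)$ entry of $U(m)$ range over cosets of
dual lattices, which gives the measure.

(2) Let $e_m$ be the orthogonal projection onto the $(H_m,\psi)$-eigenvectors. On $K_m$-fixed
vectors it is the average over $U(m)$ against $\psi^{-1}$, so $(e_mW)(1)=W(1)$. The integral is
$\on{vol}(U(m))\langle e_mW,e_mW'\rangle$, and (1) evaluates it.
\end{proof}

Let $\cC_n=C_c^\infty(U\bs G,\psi^{-1})$, with $G$ acting by right translation. For
$\xi\in\cC_n$ and $W\in\cW(\pi)$ put $(\xi,W)=\int_{U\bs G}\xi W$, and define
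\[\xi_\pi=\sum_W(\xi,W)\,\ov W,\qquad J_\pi(\xi)=\xi_\pi(1).\]
The sum is over an orthonormal basis of $\cW(\pi)^{K_m}$, for any $K_m$ fixing $\xi$. The map
$\xi\mapsto\xi_\pi$ is $G$-equivariant, and $(\xi,W)=\int_{U\bs P}\xi_\pi W$ for all $W$. Every
element of $\cC_n$ has the form $\xi_f(g)=\int_Uf(ug)\psi(u)du$ with $f\in C_c^\infty(G)$, and
$(\xi_f,W)=(\pi(f)W)(1)$.

For large $m$, independent of $\pi$, Lemma \ref{howe}(2) gives
\[J_\pi(\xi_f)=\int_{U(m)}\tr\big(\pi(u)^{-1}\pi(f)\big)\psi(u)\,du .\]
So $J(\xi):\pi\mapsto J_\pi(\xi)$ is continuous with compact support, and the Plancherel
formula gives $\xi(1)=\int J_\pi(\xi)\,d\mu$. Translating, we get
$\xi=\int\xi_\pi\,d\mu$. Pairing with $\xi'\in\cC_n$ in $L^2(U\bs G)$ then gives
\begin{equation}\label{WP}
\langle\xi,\xi'\rangle=\int\sum_W(\xi,W)\ov{(\xi',W)}\,d\mu(\pi)
=\int\langle\xi_\pi,\xi'_\pi\rangle\,d\mu(\pi).
\end{equation}
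A second use of Lemma \ref{howe}(2) shows that, for $\xi,\xi'$ fixed by $K_m$,
\begin{equation}\label{B}
B_n(\xi,\xi'):=\int J_\pi(\xi)\ov{J_\pi(\xi')}\,d\mu(\pi)
=\int_{U(m)}\langle u\xi,\xi'\rangle\,\psi(u)\,du .
\end{equation}

\subsection{Orbital integrals}
Let $n>1$ and $\Omega=\{g:(g^{-1})_{n1}\neq0\}$. This open set is stable under right
multiplication by $P$, and its complement has measure zero. Each $g\in\Omega$ is uniquely
$v'\,c\,w(h)\,v$, where $v'\in U$ differs from $1$ only in the first row,
$c=1/(g^{-1})_{n1}$, $h\in G_{n-1}$ and $v\in N$. In these coordinates
$dg=|\det h|\,dv'\,\dm c\,dh\,dv$. For $\xi\in\cC_n$ put
\[\xi_c(h)=\int_N\xi(c\,w(h)v)\psi(v)\,dv,\qquad O_\xi(a)=\int_U\xi(\dot au)\psi(u)\,du .\]
Restricting $c$ to a compact subset of $F^\times$ defines a closed subset of $G$. There
$\xi(c\,w(h)v)$ has compact support modulo $U_{n-1}$. Hence $\xi_c$ lies in $\cC_{n-1}$ and is
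locally constant in $c$. We have $O_{\xi_f}(a)=O(a,f)$ and
\begin{equation}\label{rec}
O_\xi(a)=O_{\xi_{a_n}}(a'),\qquad\Delta(a)=|\det\dot a'|\,\Delta(a').
\end{equation}
By induction, $O_\xi$ is given by a convergent integral and is locally constant on $A$.

Let $R\geq R(a):=\max(1,\val a_1,\dots,\val a_{n-1})$. Conjugation by $\dot a$ carries the
lower unipotent part of $K_R$ into the kernel of $\psi$ on $U$. So, up to a scalar, there is a
unique $K_R$-invariant element of $\cC_n$ supported on
\[U\dot aK_R=U\,\{\dot b:b\in a(1+\varpi^R\cO)^n\}\,(U\cap K_R).\]
We call it $\xi_{a,R}$ and fix the scalar by
$O_{\xi_{a,R}}(b)\Delta(b)=\prod_k\delta^R_F(b_k/a_k)$. These orbital integrals span
$C_c^\infty(A)$. The description of the support and \eqref{rec} give
\begin{equation}\label{slice}
|\det h|\,(\xi_{a,R})_c(h)=\delta_F^R(c/a_n)\,\xi_{a',R}(h).
\end{equation}

\begin{thm}\label{parseval}
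For $\xi,\xi'\in\cC_n$, the functions $O_\xi,O_{\xi'}$ lie in $L^2(A,\Delta\,\dm a)$, and
\[B_n(\xi,\xi')=\int_AO_\xi\,\ov{O_{\xi'}}\,\Delta\,\dm a .\]
\end{thm}
\begin{proof}
We use induction on $n$. For $n=1$ this is Parseval's identity on $F^\times$.

Suppose first that $\xi'$ is supported in $\Omega$. On its support, $c$ and $v$ lie in compact
sets. Take $m$ so large that $N\cap U(m)$ contains the $v$-support of both $\xi$ and $\xi'$ for
these $c$. The group $U_{n-1}(m)$ normalizes $N\cap U(m)$ and fixes its character $\psi$. So
for $u'\in U_{n-1}(m)$,
\[\int_{N\cap U(m)}\langle vu'\xi,\xi'\rangle\psi(v)\,dv
=\int_{F^\times}\int_{U_{n-1}\bs G_{n-1}}\xi_c(hu')\,\ov{\xi'_c(h)}\,|\det h|\,dh\,\dm c .\]
Integrate against $\psi(u')$ and apply \eqref{B} on both sides, increasing $m$ if necessary.
We obtain
\[B_n(\xi,\xi')=\int_{F^\times}B_{n-1}\big(|\det|^{1/2}\xi_c,\ |\det|^{1/2}\xi'_c\big)\,\dm c .\]
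The inductive hypothesis and \eqref{rec} give the stated identity for such $\xi'$.

Let $\mathcal V\subset L^2(\mu)$ be the closure of the space of $J(\xi')$ with $\xi'$ supported
in $\Omega$. We claim that $J(\xi)\in\mathcal V$ for every $\xi\in\cC_n$. Let
$z\in L^2(\mu)$ be orthogonal to $\mathcal V$. For $m\geq1$ let $\xi^{(m)}$ be the average of
$\xi$ over $P\cap K_m$, and put
\[\ell_m(\xi)=\int\ov{z(\pi)}\,J_\pi(\xi^{(m)})\,d\mu(\pi).\]
The number $J_\pi(\xi^{(m)})$ is the integral of $\xi_\pi$ over $U\bs P$ against a compactly
supported function that does not depend on $\pi$. By \eqref{WP} and Cauchy--Schwarz, $\ell_m$
is bounded for the $L^2$-norm. It vanishes on functions supported in $\Omega$, because $\Omega$
is stable under $P$. These functions are dense in $L^2$, so $\ell_m=0$. Choosing $K_m$ to fix
$\xi$ shows that $z$ is orthogonal to $J(\xi)$. This proves the claim.

By the first case, $J(\xi')\mapsto O_{\xi'}$ extends to an isometry
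$\Lambda:\mathcal V\to L^2(A,\Delta\,\dm a)$. For any $\xi$, the first case also shows that
$\Lambda J(\xi)$ and $O_\xi$ have the same pairing with every $O_{\xi_{a,R}}$. Hence
$O_\xi=\Lambda J(\xi)$, and the theorem follows.
\end{proof}

\begin{prop}\label{kz}
Let $z$ be a finite regular function on $\fX_n$. There is a locally constant function
$k_z\in L^2(A,\Delta\,\dm a)$ such that
\begin{equation}\label{kzdef}
\int z(\pi)J_\pi(\xi)\,d\mu(\pi)=\int_Ak_z\,O_\xi\,\Delta\,\dm a\qquad(\xi\in\cC_n).
\end{equation}
The formula of Theorem \ref{main}(3) holds with $k_z$ in place of $\cK_\phi$.
\end{prop}
\begin{proof}
Let $\xi^\circ\in\cC_n$ be supported on $UH_m$ and equal to $\psi^{-1}$ on $H_m$. Then
$(\xi^\circ,W)$ is a fixed positive multiple of $(e_mW)(1)$. By (W1) and Lemma \ref{howe}(1),
the image of $e_m$ has dimension at most one. Choose $m$ at least the conductor of every
tempered $\pi$ in the components supporting $z$. For these $\pi$, (W3) shows that the image
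contains a vector with $W(1)=1$, and its squared norm is $\on{vol}(U(m))^{-1}$. So
$J_\pi(\xi^\circ)$ is a nonzero constant on these components, and we rescale $\xi^\circ$ to
make it $1$.

Apply to $\xi^\circ$ the element of the Bernstein center that acts on the complex conjugate of
$\pi$ by $\ov{z(\pi)}$. This gives $\xi^z\in\cC_n$ with $J(\xi^z)=\bar z$. By Theorem
\ref{parseval}, $k_z=\ov{O_{\xi^z}}$ has the required properties.

Let $f$ be bi-invariant under $K_m$, and let $W$ run over an orthonormal basis of
$\cW(\pi)^{K_m}$. By (W1),
\[\Theta_\pi(f)=\int_{U\bs P}\sum_W(\pi(f)W)(h)\,\ov{W(h)}\,dh
=\int_{U\bs P}J_\pi(\xi_{f^h})\,dh .\]
The integral of the absolute value is at most $\|f\|_{L^1}\dim\pi^{K_m}$, which is bounded
independently of $\pi$. Integrate against $z\,d\mu$, exchange the integrals, and use
\eqref{kzdef}.
\end{proof}

\section{A Mellin--Barnes formula}

For $R\geq R(a)$ put $j^R_\pi(a)=J_\pi(\xi_{a,R})$. Since $\xi_{a,R}$ is fixed by $K_R$, this
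vanishes unless $V_\pi\in\fX_n^{<R}$. For $n=1$ and $V_\pi\in\fX_1^{<R}$ it is $\pi(a_1)$. Put
$d_k=\sum_{i\le k}i\,\val a_i$, so that $d_{n-1}=\val\det\dot a'$.

\begin{prop}\label{recursion}
If $n>1$ and $V_\pi\in\fX_n^{<R}$, then
\[j^R_\pi(a)=\det V_\pi(a_n)\int\gamma_{d_{n-1}}(V_\pi\otimes V_\tau^\vee)\,j^R_\tau(a')\,d\mu(\tau),\]
where $\tau$ runs over the tempered dual of $G_{n-1}$.
\end{prop}
\begin{proof}
Write $\xi=\xi_{a,R}$, $\xi'=\xi_{a',R}$ and $d=d_{n-1}$. By (W1) there is a $W\in\cW(\pi)$
whose restriction to $P$ is supported on $U(P\cap K_R)$ and is constant on $P\cap K_R$, with
value the inverse of the measure of this support in $U\bs P$. By injectivity, $W$ is fixed by
$P\cap K_R$. Since $\xi_\pi$ is fixed by $K_R$, we have
$(\xi,W)=\int_{U\bs P}\xi_\pi W=j^R_\pi(a)$.

On the support of $\xi$, the coordinate $v$ lies in $N\cap K_R$, so it fixes $W$ and
$\psi(v)=1$. The central character is trivial on $1+\varpi^R\cO$. Therefore \eqref{slice} gives
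\[(\xi,W)=\det V_\pi(a_n)\int_{U_{n-1}\bs G_{n-1}}\xi'(h)\,W(w(h))\,dh
=\det V_\pi(a_n)\,\langle\xi',\zeta\rangle,\]
where $\zeta(h)$ is $\ov{W(w(h))}$ if $\val\det h=d$ and $0$ otherwise.

We check that $\zeta\in\cC_{n-1}$. If $h$ has diagonal Iwasawa component $(h_i)$ and
$W(w(h))\neq0$, then $|1/h_1|,|h_1/h_2|,\dots$ are bounded. So every $|h_i|$ is bounded below,
and fixing $|\det h|$ leaves a compact set modulo $U_{n-1}$.

Both $\xi'$ and $\zeta$ are fixed by $K_R\cap G_{n-1}$. Let $W'\in\cW(\tau)$ be fixed by this
group. The integral on the right of (W2) equals $\ov{W'(1)}$. Comparing coefficients of
$q^{d(1/2-s)}$ in (W2) gives
\[\ov{(\zeta,W')}=\gamma_d(V_\pi\otimes V_\tau^\vee)\,\ov{W'(1)} .\]
Now apply \eqref{WP} for $G_{n-1}$ to $\langle\xi',\zeta\rangle$.
\end{proof}

\begin{thm}\label{MB}
Let $p$ be arbitrary and let $z$ be a finite regular function on $\fX_n$. For $R$ large,
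locally uniformly in $a$,
\[k_z(a)=\int z(V_n)\prod_{k=1}^n\det V_k(a_k)
\prod_{k=1}^{n-1}\gamma_{d_k}(V_{k+1}\otimes V_k^\vee)\prod_{k=1}^nd\mu(\pi_k),\]
where $\pi_k$ runs over the tempered representations of $G_k$ with
$V_k=V_{\pi_k}\in\fX_k^{<R}$.
\end{thm}
\begin{proof}
By Proposition \ref{recursion}, the right side is $\int z(\pi)j^R_\pi(a)\,d\mu(\pi)$. By
\eqref{kzdef}, this is the mean of $k_z$ over $a(1+\varpi^R\cO)^n$. Finally, $k_z$ is locally
constant.
\end{proof}

\section{The Plancherel measure and maximal tori}

Assume from now on that $p>n$. Let $E$ have degree $n$ and let $\theta$ be a character of
$E^\times$. For a field factor $L$ of $Y_E$, let $\chi_L$ be the restriction of
$(\theta\circ\alpha)^{-1}$ to $L^\times$. Then
\begin{equation}\label{Ad}
\Ind\theta\otimes(\Ind\theta)^\vee=\Ind1_E\oplus\bigoplus_L\Ind\chi_L .
\end{equation}
Call $\theta$ \emph{admissible} if $\chi_L$ is ramified for every inner $L$. Put
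\[\mu_E(s,\theta)=\theta(-1)^{n-1}\prod_{L\text{ inner}}\gamma(0,\chi_L)
\prod_{L\text{ outer}}\gamma(s,\chi_L)\]
if $\theta$ is admissible, and $\mu_E(s,\theta)=0$ otherwise.

\begin{thm}\label{abel}
Let $z$ be a finite regular function on $\fX_n$. The function
\begin{equation}\label{torus}
\sum_{\dim E=n}\frac1{|\Aut E|}\int_{\widehat{E^\times}}z(\Ind\theta)\,\mu_E(s,\theta)\,d\theta
\qquad(\RE s>1)
\end{equation}
is rational in $q^{-s}$ and regular at $s=0$. Its value there is $\int z\,d\mu$.
\end{thm}

\subsection{Admissible characters}
The first lemma is Howe's parametrization \cite{Ho}, in the form we need.

\begin{lemma}\label{pairs}
For $k<p$, induction is a bijection from isomorphism classes of pairs $(M,\theta)$, with $M$ a
field of degree $k$ and $\theta$ admissible, to irreducible $k$-dimensional representations of
$W_F$.
\end{lemma}
\begin{proof}
Write $I_M$ for the inertia group of $W_M$. The factors $L$ correspond to the nontrivial double
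cosets $W_MgW_M$. So admissibility means:
\begin{equation}\label{star}
\text{for every }g\in W_F\setminus W_M,\ \ \theta\text{ and }\theta^g
\text{ differ on }I_M\cap g^{-1}I_Mg .
\end{equation}

Let $\sigma$ be irreducible of dimension $k<p$. The wild inertia group $I_F^+$ acts through a
$p$-group, hence by a sum of characters. Choose one, with stabilizer $W_{M'}$ and isotypic
space $\sigma'$. As $I_{M'}/I^+_F$ is procyclic, $I_{M'}$ acts on $\sigma'$ through an abelian
group. Choose a character of $I_{M'}$ in $\sigma'$, and let $W_M$ be its stabilizer in
$W_{M'}$; then $I_M=I_{M'}$. By Clifford theory its isotypic space is an irreducible
representation of $W_M$ which induces $\sigma$. This representation is a character $\theta$,
because $W_M/I_M$ is cyclic. The pair $(M,\theta)$ satisfies \eqref{star}, and Clifford theory
shows that it is determined by $\sigma$ up to conjugacy.

Conversely, let $(M,\theta)$ satisfy \eqref{star}. Then $\sigma=\Ind\theta$ is irreducible by
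Mackey's criterion. Start the construction above with $\theta|_{I_F^+}$. Then $M'\subset M$,
and $\sigma'$ contains the line on which $W_M$ acts by $\theta$. Since $I_{M'}$ acts on
$\sigma'$ through an abelian group, \eqref{star} forces $I_{M'}=I_M$. By \eqref{star} again,
the stabilizer of $\theta|_{I_M}$ in $W_{M'}$ is $W_M$. So the construction returns
$(M,\theta)$.
\end{proof}

Let $\sigma=\Ind\theta$ be as in the lemma, with $\theta$ unitary. Let $\mathsf f$ be the
residue degree of $M$ and put $t=q^{-\mathsf f}$. For $x\in\bC^\times$, let $\sigma_x$ be
induced from the twist of $\theta$ by the unramified character of $M^\times$ with value $x$ on
uniformizers. By \eqref{star}, no nontrivial automorphism of $M$ fixes
$\theta|_{\cO_M^\times}$. Hence $x\mapsto\sigma_x$ is a bijection onto the set of unramified
twists of $\sigma$, and $\sigma$ has $\mathsf f$ unramified self-twists. Moreover
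\begin{equation}\label{L}
\sigma_x\otimes|\cdot|=\sigma_{tx},\qquad
L(s,\sigma_x\otimes\sigma_y^\vee)=(1-t^sx/y)^{-1}.
\end{equation}
If $\sigma'$ is irreducible and not an unramified twist of $\sigma$, then
$\sigma\otimes\sigma'^\vee$ has no inertia invariants.

\begin{lemma}\label{sign}
For any character $\theta$ of $E^\times$, we have
$\prod_L\epsilon(\frac12,\chi_L,\psi\circ\tr)=\theta(-1)^{n-1}$, the product being over all
field factors of $Y_E$.
\end{lemma}
\begin{proof}
The flip $\iota$ of $E\otimes E$ preserves $Y_E$ and inverts $\alpha$. Let $e$ generate $E$ and
put $\beta=e\otimes1-1\otimes e\in Y_E^\times$. Then $\iota\beta=-\beta$ and
$\alpha(\beta)=(-1)^{n-1}$. If $\iota$ exchanges two factors $L$ and $L'$, the product of their
$\epsilon$-factors is $\chi_L(-1)=\chi_L(\beta)\chi_{L'}(\beta)$. If $\iota$ preserves $L$,
then $L$ is quadratic over the fixed field $L_0$, and $\chi_L$ is trivial on $L_0^\times$. The
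theorem of Fr\"ohlich and Queyrut \cite{FQ} says that the $\epsilon$-factor of such a character
is its value on a nonzero element of trace zero, that is, $\chi_L(\beta)$. So the full product
is $\theta(\alpha(\beta))^{-1}$.
\end{proof}

\subsection{A contour identity}
We write $\oint$ for the mean value over a product of circles. Fix $0<t<1$. For a symmetric
Laurent polynomial $z$ in $m$ variables, consider
\[\frac1{m!}\oint_{|x_i|=1}z(x)\det\Big(\frac1{1-Tx_i/x_j}\Big)_{i,j\le m}\qquad(|T|>1).\]
The proof below shows that this is a rational function of $T$ which is regular at $T=t$. Let
$\cL_m(z)$ be its value there. Also put
\[\cR_m(z)=\sum_k\frac1{k!}\sum_{l_1+\dots+l_k=m}\oint_{|y_i|=t^{(1-l_i)/2}}z(S_1,\dots,S_k)
\det\Big(\frac1{1-t^{l_i}y_i/y_j}\Big)_{i,j\le k},\]
where $l_i\geq1$ and $S_i$ is the segment $(y_i,ty_i,\dots,t^{l_i-1}y_i)$.

\begin{lemma}\label{contour}
$\cL_m=\cR_m$.
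\end{lemma}
\begin{proof}
By polarization we may take $z=\prod g(x_i)$ for a Laurent polynomial $g=\sum g_jx^j$. We
compare the logarithms of the formal series $1+\sum\cL_mX^m$ and $1+\sum\cR_mX^m$. When the
determinants are expanded, taking the logarithm keeps only the cyclic permutations. For
$\nu\in\bZ^m$, with indices modulo $m$, put
\[c_T(\nu)=T^{\nu_1+\dots+\nu_m}\prod_ig_{\nu_{i-1}-\nu_i}.\]
Translating $\nu$ by $(1,\dots,1)$ multiplies this by $T^m$, and only finitely many translation
classes have $c_T(\nu)\neq0$.

For $|T|>1$ use $(1-y)^{-1}=-\sum_{j<0}y^j$. The coefficient of $X^m$ in the first logarithm is
\[\frac{(-1)^{m-1}}m\oint\prod_{i\bmod m}\frac{g(x_i)}{1-Tx_i/x_{i+1}}
=-\frac1m\sum_{\max\nu<0}c_T(\nu).\]
Each translation class contributes a multiple of $\sum_{j<0}T^{mj}=(T^m-1)^{-1}$. At $T=t$ this
rational function equals $-\sum_{j\geq0}t^{mj}$. So the coefficient becomes
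$\frac1m\sum_{\max\nu\geq0}c_t(\nu)$.

The coefficient of $X^m$ in the second logarithm is
\[\sum_k\frac{(-1)^{k-1}}k\sum_{l_1+\dots+l_k=m}\oint\prod_{i\bmod k}
\frac{g(y_i)g(ty_i)\cdots g(t^{l_i-1}y_i)}{1-t^{l_i}y_i/y_{i+1}} .\]
Here $|t^{l_i}y_i/y_{i+1}|<1$, so we expand in nonnegative powers. Let $\nu_{l_1+\dots+l_i}$ be
the index of the term taken from the $i$-th geometric series, and let $\nu_{r-1}-\nu_r$ be the
index of the term taken from the $r$-th factor $g$. The integral is then the sum of $c_t(\nu)$
over all $\nu$ that are nonnegative on the set $Q=\{l_1,l_1+l_2,\dots,m\}$.

This $Q$ runs over the $k$-element subsets of $\bZ/m$ that contain $m$. By rotation invariance,
$\frac1k$ times the sum over these subsets is $\frac1m$ times the sum over all $k$-element
subsets. The coefficient is therefore
\[\frac1m\sum_\nu c_t(\nu)\sum_{\emptyset\neq Q\subset\{i:\,\nu_i\geq0\}}(-1)^{|Q|-1}
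=\frac1m\sum_{\max\nu\geq0}c_t(\nu).\qedhere\]
\end{proof}

\subsection{Proof of Theorem \ref{abel}}
We may assume that $z$ is supported on one component. Its points are
\[V=\bigoplus_\sigma\bigoplus_{i=1}^{m_\sigma}\sigma_{x_{\sigma,i}},\]
where $\sigma$ runs over finitely many unitary irreducible representations, no two of which are
unramified twists of each other. By linearity we may assume $z=\prod_\sigma z_\sigma$, with
$z_\sigma$ a symmetric Laurent polynomial in the $x_{\sigma,i}$. Inside a product over $\sigma$
we drop the index $\sigma$ from $m$, $t$ and $x_i$. The number
$C=q^{\fa(V\otimes V^\vee)/2}$ is constant on the component. We show that the two sides of the
theorem are
\begin{equation}\label{sides}
C\prod_\sigma t^{-\binom m2}\cL_m(z_\sigma)\qquad\text{and}\qquad
C\prod_\sigma t^{-\binom m2}\cR_m(z_\sigma).
\end{equation}
Lemma \ref{contour} then finishes the proof.

\emph{The tori.} By Lemma \ref{pairs}, only $E=\prod M_\sigma^{m_\sigma}$ contributes to
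\eqref{torus}. The components of $\widehat{E^\times}$ that contribute form one orbit under
$\Aut E$, with stabilizer $\prod S_{m_\sigma}$. Each has measure
\[\on{vol}(\cO_E^\times)^{-1}=q^{\fa(\Ind1_E)/2}\prod_\sigma(1-t)^{-m}.\]
By \eqref{Ad}, \eqref{L} and Lemma \ref{sign}, the expression \eqref{torus} equals
\[Cq^{-bs}\prod_\sigma\frac1{m!\,(1-t)^m}\oint_{|x_i|=1}z_\sigma(x)
\prod_{i\neq j}\frac{1-t^sx_i/x_j}{1-t^{1-s}x_i/x_j},\qquad
b=\sum_{L\text{ outer}}\fa(\Ind\chi_L).\]

Put $T=t^{1-s}$, so that $|T|>1$. For a monomial $x^\nu$, expand
$\oint x^\nu\prod_{i\neq j}(1-Tx_i/x_j)^{-1}$ in powers of $T^{-1}$. The result is the
generating function of the solutions of a linear system in positive integers, graded by their
sum. By the Hilbert--Serre theorem it is rational in $T$, and its poles in $\bC^\times$ are
roots of unity. So \eqref{torus} is rational and regular at $s=0$, where $T=t$. Moreover we may
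set $s=0$ in $q^{-bs}$ and in the numerators before continuing in $T$. Cauchy's determinant
\[\frac1{(1-T)^m}\prod_{i\neq j}\frac{1-x_i/x_j}{1-Tx_i/x_j}
=T^{-\binom m2}\det\Big(\frac1{1-Tx_i/x_j}\Big)\]
now gives the first expression in \eqref{sides}.

\emph{The Plancherel measure.} The discrete series that occur in \eqref{planch} have
semisimple parameter $\bigoplus_{x\in S}\sigma_x$, for a segment $S=(y,\dots,t^{l-1}y)$ with
$|y|=t^{(1-l)/2}$. Such a representation has $\mathsf f$ unramified self-twists. The absolute
values of all the $\epsilon$-factors in \eqref{planch} and \eqref{mass} multiply to $C$.
Segments with different $\sigma$ contribute nothing more, so the remaining integral is a
product over $\sigma$.

For one segment, as $s\to0$,
\[\Big|\prod_{x,x'\in S}\frac{1-t^sx/x'}{1-t^{1-s}x/x'}\Big|
\sim|1-t^s|\,\frac{\prod_{i=1}^{l-1}(t^{-i}-1)}{\prod_{i=1}^l(1-t^i)}
=|1-t^s|\,\frac{t^{-\binom l2}}{1-t^l}.\]
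Also $|1-t^s|/|\gamma(s,1)|\to\mathsf f(1-q^{-1})$. So \eqref{mass} contributes
$t^{-\binom l2}/(1-t^l)$. Two segments $S,S'$ with the same $\sigma$ contribute the telescoping
product
\[\prod_{x\in S,\,x'\in S'}\frac{(1-x/x')(1-x'/x)}{(1-tx/x')(1-tx'/x)}
=t^{-ll'}\frac{(y-y')(t^ly-t^{l'}y')}{(y-t^{l'}y')(t^ly-y')}.\]
This is nonnegative on the contours, because complex conjugation maps each segment to its set
of inverses. By Cauchy's determinant, the product of all these contributions for
$S_1,\dots,S_k$ is
\[t^{-\binom m2}\det\Big(\frac1{1-t^{l_i}y_i/y_j}\Big).\]
This gives the second expression in \eqref{sides}. \qed

\section{Proof of the main results}

\subsection{Proof of Theorem \ref{main}}
Let $z$ be supported on $\fX_n^{<r}$ and let $R\geq r$. The integrand in Theorem \ref{MB} is a
regular function on $\prod_k\fX_k^{<R}$. It is therefore a finite sum of products of finite
regular functions of the separate variables. Apply Theorem \ref{abel} to each variable. The
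integral in Theorem \ref{MB} becomes the value at $s=0$ of the rational function given, for
$\RE s>1$, by
\begin{equation}\label{spectral}
\begin{split}
\sum_{(E_k)}\prod_{k=1}^n\frac{\kappa_{E_k}(a_k)}{|\Aut E_k|}\int z(\Ind\theta_n)
&\prod_{k=1}^{n-1}\gamma_{d_k}\big(\Ind\theta_{k+1}\otimes(\Ind\theta_k)^\vee\big)\\
\times&\prod_{k=1}^n\theta_k(a_k)\,\mu_{E_k}(s,\theta_k)\,d\theta_k .
\end{split}
\end{equation}
Here $\theta_k$ runs over the unitary characters of $E_k^\times/E_k^{(R)}$.

Norms preserve the subgroups $E^{(R)}$, so Lemma \ref{tate} applies to all the characters that
occur. It gives
\begin{align*}
\gamma_{d_k}\big(\Ind\theta_{k+1}\otimes(\Ind\theta_k)^\vee\big)
&=\lambda_{X_k}\int_{|x|=q^{d_k}}\psi^R_{X_k}(x)\,|x|^{1/2}\,
\frac{\theta_k(\Nm^-x)}{\theta_{k+1}(\Nm^+x)}\,\dm x,\\
\mu_{E_k}(s,\theta_k)&=\int\Psi^R_{E_k}(s,y)\,\theta_k\big((-1)^{k-1}\alpha(y)\big)\,\dm y .
\end{align*}
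The first integrand has compact support, the second is integrable for $\RE s>1$, and the
$\theta_k$ range over compact sets. So we may substitute these formulas in \eqref{spectral} and
integrate over the $\theta_k$ first.

Apart from the factor $z(\Ind\theta_n)$, the character $\theta_k$ appears only through
$\theta_k(b_k)$. The integral over $\theta_k$ is thus $\delta^R_{E_k}(b_k)$ for $k<n$, and
$z_{E_n}(b_n)$ for $k=n$. Since $|\alpha(y)|=1$, we have $|b_k|=|a_k|^k|x_k|/|x_{k-1}|$. Hence
the conditions $|x_k|=q^{d_k}$ hold automatically on the support of
$\prod_{k<n}\delta^R_{E_k}(b_k)$, and may be dropped.

We conclude that \eqref{spectral} equals $\cK^R_\phi(a;s)$, and that the integrals in \eqref{K}
converge absolutely. This proves (1). By Theorem \ref{MB}, $\cK^R_\phi(a;0)=k_z(a)$ for large
$R$, locally uniformly in $a$. Parts (2) and (3) now follow from Proposition \ref{kz}. \qed

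\subsection{Proof of Theorem \ref{kernel}}
Only representations with $V_\pi\in\fX_n^{<r}$ contribute to $\Phi_\rho(f)$. For such tempered
$\pi$, compute $\gamma(s,\pi,\rho,\psi)$ from the Weil--Deligne parameter. It is a Laurent
polynomial in $q^{-s}$, of bounded degree and with bounded coefficients, times at most
$\dim\rho$ factors $(1-\beta q^{s-1})^{-1}$ with $|\beta|\le1$. So the series
$\sum_d\gamma_d(\rho\circ V_\pi)$ converges absolutely and uniformly to
$\gamma(\frac12,\pi,\rho,\psi)$. Therefore
\[\Phi_\rho(f)=\sum_d\Phi_{z_d}(f),\]
where $z_d(V)$ is $\gamma_d(\rho\circ V)$ on $\fX_n^{<r}$ and $0$ elsewhere.

If scalars act in $\rho$ by $c^e$, then $z_d(\pi\otimes|\det|^u)=q^{-deu}z_d(\pi)$. So
$\Phi_{z_d}$ is supported on the set $|\det g|=q^{de}$, and for $e\neq0$ only finitely many $d$
contribute.

By Theorem \ref{main}, it remains to show that $(z_d)_E=\phi^{d,r}_E$. The parameter
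$\Ind\theta$ factors through the $L$-group of the torus $E^\times$, which maps to
$(\bC^\times)^n\rtimes S_n$. On this $L$-group, $\rho_\pm$ is the dual of $\wt_\pm$ followed by
the monomial representation of the $L$-group of $D_\pm^\times$. Functoriality of the Langlands
correspondence for tori gives
\[\rho_\pm\circ\Ind\theta=\Ind(\theta\circ\wt_\pm).\]
For a character $\chi$ of a field, $\gamma(s,\chi)^{-1}$ is the factor
$\gamma(1-s,\chi^{-1})$ formed with $\psi^{-1}$. Let $\theta$ be unitary and trivial on
$E^{(r)}$, so that $\theta\circ\wt_\pm$ is trivial on $D_\pm^{(r)}$. For $\RE s<0$, Lemma
\ref{tate} gives
\[\gamma(s,\rho\circ\Ind\theta)=\frac{\lambda_{D_+}}{\lambda_{D_-}}\iint\psi^r_{D_+}(x)
\prod_L\big(\psi^r_L(-y_L)-1\big)\,\theta\Big(\frac{\wt_-(y)}{\wt_+(x)}\Big)\,
|x|^{1-s}|y|^s\,\dm x\,\dm y .\]
The coefficient of $q^{d(1/2-s)}$ is the integral over $|x|=q^d|y|$, taken at $s=\frac12$. On
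the support of the integrand, the components of $x$ are bounded above and those of $y$ are
bounded below, so this integral is over a compact set. Multiplying by $\theta(b)$ and
integrating over $\theta$ gives \eqref{phi}. \qed

\subsection{Proof of Corollary \ref{character}}
Let $R$ be large. Iterate Proposition \ref{recursion} and repeat the proof of Theorem
\ref{main}, leaving the last variable fixed at $\Ind\theta$. This gives
$j^R_{E,\theta}(a;0)=j^R_\pi(a)$.

Fix $v\in\bZ$. It suffices to treat $f$ supported on $\val\det g=v$, and $a$ with
$\val\det\dot a=v$. Twisting $\pi$ by an unramified character $\chi$ multiplies both
$\Theta_\pi(f)$ and $j_\pi^R(a)$ by $\chi(\varpi)^v$. If $\chi(\varpi)^v\neq1$ for some
self-twist $\chi$ of $\pi$, then both vanish and there is nothing to prove.

Otherwise, let $z$ be supported on the component of $\pi$, with
$z(\pi\otimes\chi)=\chi(\varpi)^{-v}$ divided by the Plancherel measure of that component. This
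is a finite regular function. We have $\Phi_z(f)=\Theta_\pi(f)$, and by \eqref{kzdef}
$k_z(a)=j^R_\pi(a)$ for large $R$. The corollary follows from Proposition \ref{kz}. \qed

\end{document}
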